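# Optimal explicit and zero-error separations in number-on-forehead communication

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge3$ we give an explicit $k$-player function, on $n$ bits per player, with randomized number-on-forehead complexity $O(1)$ and nondeterministic complexity $\Omega(n/2^k)$. Both constants are absolute. The best previous explicit bounds were $\Omega(\sqrt n)$ for three players and $\Omega(\log n)$ for four or more. We also construct, for every fixed $k\ge3$, a total function with *zero-error* complexity $O(1)$ and deterministic complexity $2^{\Omega(\sqrt{\log n})}$. Thus $\mathsf P\ne\mathsf{ZPP}$ and $\mathsf P\ne\mathsf{NP}\cap\mathsf{coNP}$ in this model, in contrast with the two-party model. Finally, we prove a Fourier decay theorem for cylinder intersections, which gives a linear lower bound for deciding whether $\langle x,y\rangle+\langle y,z\rangle+\langle z,x\rangle=0$.

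## 1. Introduction

In the number-on-forehead (NOF) model [CFL83], $k$ players compute $f(x_1,\dots,x_k)$, with $x_i\in\{0,1\}^n$, by writing on a blackboard. Player $i$ sees $x_{-i}$, the tuple of all inputs other than $x_i$. All functions in this paper are total, and logarithms are to base 2.

A *cylinder intersection* is a set whose indicator is $\prod_i f_i(x_{-i})$ with each $f_i$ Boolean. We use four complexity measures:

- $\mathrm D(f)$ is the deterministic complexity.
- $\mathrm R(f)$ is the public-coin complexity with error $1/3$.
- $\mathrm R_0(f)$ is the worst-case expected cost of the best public-coin protocol that never errs.
- $\mathrm N(f)$, the nondeterministic complexity, is the logarithm of the least number of cylinder intersections whose union is $f^{-1}(1)$.

A deterministic protocol of cost $c$ partitions the inputs into at most $2^c$ cylinder intersections, on each of which $f$ is constant. Hence $\mathrm N(f)\le \mathrm D(f)\le n+1$.

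### 1.1 Previous results

For two players, Equality has $\mathrm R=O(1)$ and $\mathrm D=\Omega(n)$. Finding an explicit counterpart for three or more players is a central problem about the NOF model. The following lower bounds on $\mathrm D$ were known for functions with $\mathrm R=O(1)$.

| Work | Players | Lower bound |
|---|---|---|
| Beame, David, Pitassi, Woelfel [BDPW10] | any fixed $k$ | $\Omega(n)$ by counting; $\Omega(\log n)$ explicitly |
| Kelley, Lovett, Meka [KLM24] | 3 | $\Omega(n^{1/3})$ |
| Kelley, Lyu [KL25] | 3 | $\Omega(n^{1/2})$ |
| Jaber, Liu, Lovett, Ostuni, Sawhney [JLLOS25] | 3 and 4 | $n^{\Omega(1)}$ and $\Omega(\log\log\log n)$ respectively, for Exactly-$N$ |
| Yang, Zhang [YZ25] | $k$ | $\Omega(n/2^k)$, for one-way protocols only |

Both [KLM24] and [KL25] pose the extension to four or more players as an open problem.

### 1.2 New results

Our first theorem solves the explicit separation problem.

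**Theorem 1.** For all $k\ge3$ and $n\ge192\cdot2^k$ there is a function $f:(\{0,1\}^n)^k\to\{0,1\}$, computable in time $\mathrm{poly}(n)$, with
$$\mathrm R(f)\le193,\qquad \mathrm D(f)\ge \mathrm N(f)\ge \frac{n}{2^{k+5}}-1 .$$
The randomized protocol uses $O(\log n)$ random bits and never errs on 1-inputs.

For every fixed $k$ this is optimal up to constants. For growing $k$ it matches $\Omega(n/2^k)$, the order of the best lower bound known for any explicit function [BNS92, CT93, Raz00]. In particular, it gives an explicit function in $\mathsf{coRP}\setminus\mathsf{NP}$ for all $k\le(1-\delta)\log n$, where $\delta>0$ is any constant. As usual, these classes refer to communication $\mathrm{polylog}(n)$.

The second theorem concerns randomness without error. For two players, $\mathrm D(f)$ is at most quadratic in $\max(\mathrm N(f),\mathrm N(1-f))$ [AUY83], so $\mathsf P=\mathsf{ZPP}=\mathsf{NP}\cap\mathsf{coNP}$. This fails with three players.

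**Theorem 2.** Fix $k\ge3$. For every $d\ge k$ there is a total $k$-player function $f$ on $n=2^{O_k(d^2)}$ bits per player with
$$\mathrm R_0(f)=O_k(1),\qquad \mathrm N(f),\ \mathrm N(1-f)\le d+O_k(1),\qquad \mathrm D(f)\ge2^{d-1}.$$
In particular $\mathrm D(f)\ge 2^{\Omega_k(\sqrt{\log n})}$. Hence $\mathsf P\neq\mathsf{ZPP}$ and $\mathsf P\ne\mathsf{NP}\cap\mathsf{coNP}$ for $k$ players.

To our knowledge these separations were not known even non-explicitly. The gap between $\mathrm D$ and $\mathrm N$ is the largest possible, since $\mathrm D(f)\le k2^{\mathrm N(f)}$ always holds.

The function of [KLM24] tests whether three pseudorandom colours are equal. Our third theorem treats the test of whether such colours sum to zero. The discrepancy norm $\|\cdot\|_\square$ is defined in Section 2, and $\mu$ denotes the uniform measure.

**Theorem 3.** Let $k\ge3$, let $X=X_1\times\dots\times X_k$ be finite, and let $M=2^m\ge2$. Let $c_i:X_{-i}\to\mathbb F_2^m$ satisfy $\|\chi\circ c_i\|_\square\le M^{-3}$ for every $i$ and every nontrivial character $\chi$. Put $S=\{x:\sum_ic_i(x_{-i})=0\}$. Then
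$$\mathrm R(1_S)\le2k,\qquad \mathrm N(1_S)\ge\frac m{2k}-\log(5k^2).$$
Moreover, every cylinder intersection $T$ satisfies
$$\frac{|T\cap S|}{|S|}\le10k^3\,\mu(T)^{1/(2k+1)}.$$

For fixed $k$ and $\mu(T)=2^{-t}$, the last bound decays as $2^{-\Omega(t)}$. The corresponding bound in [KLM24, Theorem 2.4], for a different class of sets, is $2^{-\Omega(t^{1/3})}$.

For example, let $q$ be a power of 2 and $x,y,z\in\mathbb F_q^6$, so that $n=6\log q$. Deciding whether
$$\langle x,y\rangle+\langle y,z\rangle+\langle z,x\rangle=0$$
takes 6 bits with public coins and at least $n/36-6$ bits nondeterministically.

After Section 2, the three proofs can be read independently.

## 2. Preliminaries

Expectations and $L^2$ norms use the uniform measure unless stated otherwise. A function is *bounded* if it takes values in $[-1,1]$. A *cylinder product* on $Y_1\times\dots\times Y_\ell$ is a product $\prod_j u_j$, where $u_j$ is bounded and does not depend on $y_j$. Define
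$$\|F\|_\square=\max\{|\mathbb E\,Fu| : u\text{ is a cylinder product}\}.$$

For $\ell\ge2$, removing $u_\ell$ by Cauchy–Schwarz gives
$$\|F\|_\square^2\le\mathbb E_{y_\ell,y_\ell'}\,\|F(\cdot,y_\ell)F(\cdot,y'_\ell)\|_\square. \tag{1}$$
Applying Cauchy–Schwarz in every coordinate gives the standard inequality [BNS92, CT93, Raz00], valid for $\ell\geq1$:
$$\|F\|_\square^{2^\ell}\le\mathbb E_{y^0,y^1}\prod_{\omega\in\{0,1\}^\ell}F(y_1^{\omega_1},\dots,y_\ell^{\omega_\ell}). \tag{2}$$

The next bound is also standard.

**Lemma 4.** Let $\chi$ be a nontrivial additive character of $\mathbb F_{2^n}$. Then the function $\chi(y_1\cdots y_\ell)$ on $(\mathbb F_{2^n})^\ell$ has $\|\chi(y_1\cdots y_\ell)\|_\square\le2\cdot2^{-n/2^{\ell-1}}$.

*Proof.* Let $\Delta_\ell$ be the maximum of this norm over nontrivial $\chi$. Then $\Delta_1=0$. If $y_\ell\ne y'_\ell$, the character $y\mapsto\chi((y_\ell+y'_\ell)y)$ is nontrivial. So (1) gives $\Delta_\ell^2\le2^{-n}+\Delta_{\ell-1}$, and the bound follows by induction. ∎

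## 3. The optimal explicit separation

Small discrepancy of $f$ would rule out a randomized protocol. We instead place $f^{-1}(1)$ inside a level set of a *different* function, whose discrepancy is much smaller than the density of $f^{-1}(1)$.

The function $f$ tests a system of bilinear equations. A single linear combination of the equations supplies the small discrepancy. The system is also robust: if one equation fails, then a constant fraction of them fail. This supplies the protocol.

The construction is modelled on the two-party integer inner product problem of Chattopadhyay, Lovett and Vinyals [CLV19]. As in Rubinstein's protocol for disjointness [Rub18], algebraic-geometry codes remove a logarithmic factor.

### 3.1 The code

Let $\mathbb F=\mathbb F_{64}$, and let $h\ge8$ be a power of 8. We use two published facts.

- There is a function field over $\mathbb F$ of genus at most $h$ with distinct rational places $P_1,\dots,P_{7h},P_\infty$ [GS96].
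- For these fields, a generator matrix of the code obtained by evaluating the Riemann–Roch space $L(2hP_\infty)$ at $P_1,\dots,P_{7h}$ can be computed in time $\mathrm{poly}(h)$ [SAKSD01].

Write $*$ for the coordinatewise product of vectors.

**Lemma 5.** There is a linear map $E:\mathbb F^h\to\mathbb F^{7h}$, computable in time $\mathrm{poly}(h)$, such that:

1. the first $h$ coordinates of $E(u)$ are $u$;
2. every nonzero vector of the form $\sum_jE(u_j)*E(v_j)$ has at least $3h$ nonzero coordinates.

*Proof.* By Riemann–Roch, $\dim L(2hP_\infty)>h$. A nonzero element of $L(4hP_\infty)$ has at most $4h$ zeros. In particular, evaluation is injective on $L(2hP_\infty)$. Take an $h$-dimensional subcode, and put it in systematic form after permuting coordinates. Sums of products of elements of $L(2hP_\infty)$ lie in $L(4hP_\infty)$, which gives the second property. ∎

### 3.2 Proof of Theorem 1

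Let $h$ be the largest power of 8 with $24\cdot2^kh\le n$. Then $h\ge8$ and $h>n/(192\cdot2^k)$. For $u,v\in(\mathbb F^h)^{16}$ put
$$\Phi(u,v)=\sum_{j=1}^{16}E(u_j)*E(v_j)\in\mathbb F^{7h}.$$
Identify $\{0,1\}^n$ with $\mathbb F_{2^n}$. Let $\pi:\mathbb F_{2^n}\to(\mathbb F^h)^{16}$ be the $\mathbb F_2$-linear surjection that keeps the first $96h$ bits. Define
$$f(x_1,\dots,x_k)=1\iff\Phi(u,v)=0,\qquad\text{where } u=\pi(x_1\cdots x_{k-1}),\quad v=\pi(x_k).$$
This function is computable in polynomial time.

**The protocol.** Choose two independent public coordinates $p\in[7h]$. Player 1 knows $v$. For each chosen $p$ he announces $E(v_1)_p,\dots,E(v_{16})_p$, which takes 96 bits. Player $k$ knows $u$, so she can compute $\Phi(u,v)_p$. She announces whether both values are zero.

The cost is 193 bits, and 1-inputs are always accepted. By Lemma 5, a 0-input is accepted with probability at most $(4/7)^2<1/3$.

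**There are many 1-inputs.** For fixed $u$, the map $v\mapsto\Phi(u,v)$ is linear with values in $\mathbb F^{7h}$. Hence
$$\mu(f^{-1}(1))\ge64^{-7h}=2^{-42h}.$$

**Cylinder intersections of 1-inputs are small.** The first $h$ coordinates of $\Phi(u,v)$ sum to the standard inner product $\langle u,v\rangle$ on $\mathbb F^{16h}$. Let $\mathrm{Tr}:\mathbb F\to\mathbb F_2$ be the trace. Then
$$\psi(x)=(-1)^{\mathrm{Tr}\langle u,v\rangle}$$
equals 1 on $f^{-1}(1)$. So every cylinder intersection $T\subseteq f^{-1}(1)$ satisfies $\mu(T)=\mathbb E[1_T\psi]\le\|\psi\|_\square$.

Apply (1) in the coordinate $x_k$. We have $\pi(x_k+x'_k)=0$ with probability $2^{-96h}$. Otherwise $y\mapsto(-1)^{\mathrm{Tr}\langle\pi(y),\pi(x_k+x'_k)\rangle}$ is a nontrivial character of $\mathbb F_{2^n}$, and Lemma 4 applies with $\ell=k-1$. Thus
$$\|\psi\|_\square^2\le2^{-96h}+2\cdot2^{-n/2^{k-2}}\le3\cdot2^{-96h}.$$
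Therefore $\mu(T)\le2^{1-48h}$. Covering $f^{-1}(1)$ requires at least $2^{6h-1}$ such sets, and $6h>n/2^{k+5}$. ∎

## 4. Zero error versus determinism

For *promise* problems, zero-error protocols can beat deterministic ones even with two players. We let players 1 and 2 hold shares of exponentially many instances of such a problem, indexed by a point $z$. Player 3 checks the promise for all the instances, which makes the function total. He does not know $z$, so he does not know which answer is wanted.

We describe the instances by low-degree polynomials to keep the inputs short, in the spirit of the short code [BGHMRS15, DG15]. The lower bound uses a dual witness, as in the pattern matrix method [She11].

### 4.1 Two facts about polynomials

Let $\mathcal P_a$ be the space of functions $\mathbb F_2^m\to\mathbb F_2$ of degree at most $a$.

**Lemma 6.** The values of a uniformly random $p\in\mathcal P_d$ at fewer than $2^{d+1}$ distinct points are independent uniform bits.

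*Proof.* It suffices to show that, for every nonempty set $Y$ with $|Y|<2^{d+1}$, some $p\in\mathcal P_d$ has $\sum_{y\in Y}p(y)=1$. Repeatedly choose a coordinate that is not constant on the current set, and keep the smaller side. After at most $d$ steps one point remains. Take $p$ to be the indicator of the resulting subcube. ∎

The next lemma is a Boolean version of the flat extension argument for moment matrices; compare [LM09].

**Lemma 7.** Let $d\ge1$ and let $\lambda:\mathcal P_{6d}\to\mathbb F_2$ be linear. Suppose the bilinear form $(u,v)\mapsto\lambda(uv)$ on $\mathcal P_{3d}$ has rank $r<2^d$. Then there is a set $Y\subseteq\mathbb F_2^m$ with $|Y|\le r$ such that $\lambda(p)=\sum_{y\in Y}p(y)$ for all $p\in\mathcal P_{2d}$.

*Proof.* Write $y^J=\prod_{i\in J}y_i$.

*Step 1: for each $J$ of size $d$ there is $q_J\in\mathcal P_{d-1}$ with $\lambda((y^J+q_J)v)=0$ for all $v\in\mathcal P_{2d}$.*

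The functions of the coordinates in $J$ form a space of dimension $2^d>r$. So this space contains a nonzero $u$ in the radical of the form. Let $\delta$ be the indicator of an assignment to $J$ on which $u=1$. Then $\delta=u\delta$, so $\lambda(\delta v)=\lambda(u\cdot\delta v)=0$ for $v\in\mathcal P_{2d}$. Finally, $\delta$ equals $y^J$ plus terms of lower degree.

*Step 2: for $a\le3d$ and $p\in\mathcal P_a$ there is $p^*\in\mathcal P_{d-1}$ with $\lambda(pv)=\lambda(p^*v)$ for all $v\in\mathcal P_{3d-a}$.*

Write a monomial of $p$ of degree at least $d$ as $y^Jy^{J'}$, with $J,J'$ disjoint and $|J|=d$. Replace it by $q_Jy^{J'}$, which has lower degree. This preserves $\lambda(pv)$ by Step 1, because $y^{J'}v\in\mathcal P_{2d}$. Repeat until the degree is below $d$.

*Step 3: multiplication operators.* Put
$$I=\{p\in\mathcal P_{2d}:\lambda(pv)=0\text{ for all }v\in\mathcal P_d\},\qquad V=\mathcal P_{2d}/I.$$
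Then $\dim V\le r$. By Step 2 with $a=2d$, every class in $V$ has a representative in $\mathcal P_{d-1}$.

Suppose $p\in I\cap\mathcal P_{2d-1}$ and $v\in\mathcal P_d$. Step 2, applied to $y_iv$ with $a=d+1$, gives
$$\lambda(y_ipv)=\lambda\big(p\,(y_iv)^*\big)=0.$$
Thus $y_ip\in I$. Consequently the rule $M_i[p]=[y_ip]$, for $p\in\mathcal P_{2d-1}$, defines a linear operator on $V$. Using representatives in $\mathcal P_{d-1}$, we see that the $M_i$ commute and satisfy $M_i^2=M_i$.

Commuting idempotents are simultaneously diagonalizable. So $V=\bigoplus_{y\in Y'}V_y$ for some $Y'\subseteq\mathbb F_2^m$ with $|Y'|\le r$, where $M_i$ acts on $V_y$ as the scalar $y_i$. Write $[1]=\sum_y\xi_y$ with $\xi_y\in V_y$. Applying the $M_i$ gives
$$[p]=\sum_{y\in Y'}p(y)\,\xi_y$$
for every monomial of degree at most $2d$, and hence for all $p\in\mathcal P_{2d}$. Since $\lambda$ vanishes on $I$, it is defined on $V$. Take $Y=\{y\in Y':\lambda(\xi_y)=1\}$. ∎

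### 4.2 The function and its protocols

Fix an integer $s=s(k)\ge1$ with $44s\le2^{s/2^k}$. Given $d\ge k$, put
$$L=2^{d-1},\qquad m=sL,\qquad t=16m.$$

A *key* $K$ specifies, for each $a\in[t]\times\{0,1\}$, a polynomial $p_a\in\mathcal P_{6d}$ and polynomials $u_{a,i},v_{a,i}\in\mathcal P_{3d}$ for $i\in[s]$. Keys form an $\mathbb F_2$-vector space of dimension at most
$$2t(2s+1)(m+1)^{6d}=2^{O_k(d^2)}.$$
A key determines the polynomials
$$w_a=p_a+\sum_{i=1}^su_{a,i}v_{a,i}.$$

Call $K$ *valid* if for every $y\in\mathbb F_2^m$ there is a bit $\beta$ such that

- $w_{j,\beta}(y)=1$ for at least $t/4$ values of $j$, and
- $w_{j,1-\beta}(y)=0$ for all $j$.

This bit is unique, and we denote it by $\beta_K(y)$.

The inputs are two keys $x_1,x_2$ and points $z_3,\dots,z_k\in\mathbb F_2^m$, padded to a common length $n$. Put $K=x_1+x_2$ and $z=z_3+\dots+z_k$. Define
$$f=\begin{cases}\beta_K(z)&\text{if $K$ is valid,}\\0&\text{otherwise.}\end{cases}$$

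**The zero-error protocol.** Player 3 sees $K$ and announces whether it is valid. If it is not, the output is 0. Otherwise the players repeat the following round.

Choose $a=(j,\beta)$ at random. Players 1 and 2 both know $z$, and each sees one of $x_1,x_2$. Each announces the values at $z$ of the $2s+1$ polynomials with index $a$ in the key he sees. These values determine $w_a(z)$. If $w_a(z)=1$, output $\beta$.

The output is always correct, and each round succeeds with probability at least $1/8$. So $\mathrm R_0(f)\le1+8(4s+2)$. With private coins, $a$ can be announced, and the expected cost is $O_k(d)$.

**The nondeterministic bounds.** The inputs with invalid $K$ form one cylinder intersection. The remaining inputs are covered by the choices of $a$ together with a successful one-round transcript. This gives a cover of all inputs by at most $1+2t\cdot2^{4s+2}=O_k(2^d)$ cylinder intersections, on each of which $f$ is constant.

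### 4.3 The deterministic lower bound

**The distribution.** Choose $e_1,\dots,e_t,b\in\mathcal P_d$ and all $u_{a,i},v_{a,i}\in\mathcal P_{3d}$ independently and uniformly. Call this collection $\theta$. Define the key $K=K(\theta)$ by choosing the $p_a$ so that
$$w_{j,1}=e_jb,\qquad w_{j,0}=e_j(1+b).$$
Choose $x_1,z_3,\dots,z_k$ independently and uniformly, and set $x_2=x_1+K$. Expectations in this subsection refer to this distribution.

Write $e(y)=(e_1(y),\dots,e_t(y))$. If $e(y)$ has weight at least $t/4$ for every $y$, then $K$ is valid and $f=b(z)$. Hoeffding's inequality and a union bound give
$$\Pr[f\ne b(z)]\le2^m\exp(-t/8)\le2^{-m}. \tag{3}$$

**The witness.** For $\varepsilon\in\mathbb F_2^t$ let
$$W(\varepsilon)=\sum_{J\subseteq[t],\,|J|\le L}(-1)^{\sum_{j\in J}\varepsilon_j}.$$
By Fourier inversion,
$$\mathbb E_\varepsilon[W(\varepsilon)\varphi(\varepsilon)]=\varphi(0)\quad\text{whenever $\varphi$ depends on at most $L$ coordinates.} \tag{4}$$
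Also $|W|\le\sum_{i\le L}\binom ti\le(44s)^L\le B$, where $B=2^{m/2^k}$. Define
$$\psi(\theta,z)=(-1)^{b(z)}\,W(e(z)).$$
By (4), $\mathbb E\,W=1$. Together with (3), this gives
$$\mathbb E[\psi\cdot(-1)^f]\ge1-2B2^{-m}\ge\tfrac12. \tag{5}$$

It remains to show that $\psi$ has small correlation with every cylinder intersection. Put $Q=2^{k-2}$.

**Lemma 8.** Let $\zeta_1,\dots,\zeta_Q\in\mathbb F_2^m$, with $\zeta_1$ different from all the others. Put $\Psi(\theta)=\prod_{i=1}^Q\psi(\theta,\zeta_i)$. Then every character $\chi$ of the key space satisfies
$$|\mathbb E_\theta\,\Psi(\theta)\chi(K)|\le B^Q2^{-m}.$$

*Proof.* There are linear functionals $\lambda_a,\alpha_{a,i},\gamma_{a,i}$ such that
$$\chi(K)=\prod_a(-1)^{\lambda_a(p_a)}\prod_{a,i}(-1)^{\alpha_{a,i}(u_{a,i})+\gamma_{a,i}(v_{a,i})}.$$
Substitute $p_a=w_a+\sum_iu_{a,i}v_{a,i}$. Since $\Psi$ and the $w_a$ depend only on $(e,b)$, the expectation factors as
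$$\mathbb E_{e,b}\Big[\Psi\cdot(-1)^{\sum_a\lambda_a(w_a)}\Big]\ \cdot\ \prod_{a,i}\mathbb E_{u,v}(-1)^{\lambda_a(uv)+\alpha_{a,i}(u)+\gamma_{a,i}(v)}. \tag{6}$$
Let $r_a$ be the rank of $(u,v)\mapsto\lambda_a(uv)$ on $\mathcal P_{3d}$.

*Case 1: $\sum_ar_a>L$.* In the factor indexed by $(a,i)$, the average over $v$ vanishes unless $\lambda_a(u\,\cdot)=\gamma_{a,i}$. This holds for at most a $2^{-r_a}$ fraction of $u$. So (6) has absolute value at most $B^Q2^{-sL}=B^Q2^{-m}$.

*Case 2: $\sum_ar_a\le L$.* Each $w_a$ lies in $\mathcal P_{2d}$. Lemma 7 gives sets $Y_a$, depending only on $\chi$, with
$$\lambda_a(w_a)=\sum_{y\in Y_a}w_a(y),\qquad \sum_a|Y_a|\le L.$$
The first factor of (6) therefore involves the values of $e$ and $b$ at no more than $L+Q<2^{d+1}$ points. By Lemma 6, these values are independent uniform bits.

Condition on the values at all these points except $\zeta_1$. The part of the integrand that remains random is
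$$(-1)^{b(\zeta_1)}\,W(e(\zeta_1))\prod_{a:\,\zeta_1\in Y_a}(-1)^{w_a(\zeta_1)}.$$
Fix $b(\zeta_1)$. The last product depends on at most $L$ coordinates of $e(\zeta_1)$, and it equals 1 when $e(\zeta_1)=0$. By (4), averaging over $e(\zeta_1)$ leaves $(-1)^{b(\zeta_1)}$. This has mean zero, so (6) vanishes. ∎

Let $T$ be a cylinder intersection with indicator $\prod_if_i$. For fixed $(\theta,x_1)$, the function $f_3\cdots f_k$ is a cylinder product in $(z_3,\dots,z_k)$. Apply (2) to $\psi f_1f_2$ in these variables, and use Jensen's inequality in $(\theta,x_1)$. This gives
$$|\mathbb E[\psi1_T]|^Q\le\mathbb E_{z^0,z^1}\,\mathbb E_{\theta,x_1}\big[\Psi(\theta)\,A(x_1)\,A'(x_1+K)\big]. \tag{7}$$
Here $\Psi$ is formed from the $Q$ points $\sum_{i=3}^kz_i^{\omega_i}$. The functions $A$ and $A'$ are products of copies of $f_2$ and $f_1$ respectively. They are bounded, and they depend on $z^0,z^1$ but not on $\theta$.

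Fourier expansion gives
$$\mathbb E_{x_1}A(x_1)A'(x_1+K)=\sum_\chi\widehat A(\chi)\widehat{A'}(\chi)\chi(K),\qquad\sum_\chi|\widehat A(\chi)\widehat{A'}(\chi)|\le1.$$
So, by Lemma 8, the inner expectation in (7) is at most $B^Q2^{-m}$ whenever the point with $\omega=0$ differs from the other $Q-1$ points. That condition fails with probability at most $(Q-1)2^{-m}$, and the inner expectation is always at most $B^Q$. Therefore
$$|\mathbb E[\psi1_T]|\le B\,(Q2^{-m})^{1/Q}\le2^{1-3m/2^k}.$$

A deterministic protocol of cost $c$ writes $(-1)^f$ as a signed sum of at most $2^c$ indicators of cylinder intersections. Comparing with (5), and using $s\ge2^k$, we get
$$c\ge3m/2^k-2\ge3L-2\ge L=2^{d-1}.$$
This proves Theorem 2. ∎

## 5. Sums of pseudorandom colours

We now prove Theorem 3. The method of Section 3 cannot work here. The indicator $1_S=\mathbb E_\chi\prod_i\chi(c_i)$ is an average of cylinder products, so every $\psi$ that equals 1 on $S$ has $\|\psi\|_\square\ge\mu(S)$.

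Instead we show that a *fixed* cylinder intersection has very small correlation with *most* of the functions $\chi\circ c$, where $c=\sum_ic_i$.

**Proposition 9 (Fourier decay).** Under the hypotheses of Theorem 3, let $T$ be a cylinder intersection. List the numbers $|\mathbb E[1_T\,\chi(c)]|$, over all characters $\chi$, as $a_1\ge\dots\ge a_M$. Then
$$a_j\le4k^2\,j^{-1-1/(2k)}\qquad\text{for all }j.$$

The important point is that the decay is faster than $1/j$.

### 5.1 Small functions

Let $\mathcal K_i$ be the convex hull of the cylinder products on $X_{-i}$. It is compact, and it is closed under negation and multiplication. By fixing $x_j$, we see that
$$\mathbb E_{x_j}\prod_{i\ne j}F_i\in\mathcal K_j\quad\text{whenever each $F_i$ is a bounded function on $X_{-i}$.} \tag{8}$$

For $0<\sigma\le1$, call a function $F$ on $X_{-i}$ *$\sigma$-small* if it is bounded and
$$|\mathbb E\,F\varphi|\le\sigma\|\varphi\|_2+\sigma^3\qquad\text{for all }\varphi\in\mathcal K_i.$$

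**Lemma 10.** Let $M^{-1/2}\le\sigma\le1$, and let $g$ be a bounded function on $X_{-i}$. Then $g\cdot\chi(c_i)$ fails to be $\sigma$-small for fewer than $\sigma^{-2}$ characters $\chi$.

*Proof.* Suppose $J\ge1$ characters fail. For each of them choose $\varphi_\chi\in\mathcal K_i$ with
$$\mathbb E[g\,\chi(c_i)\varphi_\chi]>\sigma s_\chi+\sigma^3,\qquad s_\chi=\|\varphi_\chi\|_2>0.$$
Put $U=\sum_\chi1/s_\chi$. Divide each inequality by $s_\chi$, sum, and apply Cauchy–Schwarz:
$$J\sigma+\sigma^3U<\Big\|\sum_\chi\chi(c_i)\varphi_\chi/s_\chi\Big\|_2\le(J+M^{-3}U^2)^{1/2}\le\sqrt J+\sigma^3U.$$
For the middle inequality we expanded the square. When $\chi\ne\chi'$, the character $\chi\chi'$ is nontrivial and $\varphi_\chi\varphi_{\chi'}\in\mathcal K_i$, so the hypothesis on $c_i$ bounds the cross term. It follows that $J<\sigma^{-2}$. ∎

Write $\Lambda(F_1,\dots,F_k)=\mathbb E\prod_iF_i(x_{-i})$.

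**Lemma 11.** If $F_1,F_2$ are $\sigma$-small and $F_3,\dots,F_k$ are bounded, then $|\Lambda(F_1,\dots,F_k)|\le3\sigma^2$.

*Proof.* Put $H=F_3\cdots F_k$, $\varphi=\mathbb E_{x_1}[F_2H]$ and $\varphi'=\mathbb E_{x_2}[\varphi H]$. By (8), $\varphi\in\mathcal K_1$ and $\varphi'\in\mathcal K_2$. Also $\|\varphi'\|_2\le\|\varphi\|_2$. Hence
$$\|\varphi\|_2^2=\mathbb E\,F_2\varphi'\le\sigma\|\varphi\|_2+\sigma^3,$$
which forces $\|\varphi\|_2\le2\sigma$. So $|\Lambda|=|\mathbb E\,F_1\varphi|\le2\sigma^2+\sigma^3$. ∎

To beat $\sigma^2$ we use all $k$ functions, together with a partition form of the Loomis–Whitney inequality. A *$j$-line* is a set obtained by fixing all coordinates except the $j$th.

**Lemma 12.** Let $\rho>0$. A set $A\subseteq Y_1\times\dots\times Y_\ell$ of density at most $\rho^\ell$ can be partitioned into $A_1,\dots,A_\ell$ so that $A_j$ has density at most $\rho$ on every $j$-line.

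*Proof.* The case $\ell=1$ is trivial. For $\ell>1$, call an $\ell$-line *heavy* if $A$ has density greater than $\rho$ on it. Let $A_\ell$ consist of the points of $A$ on $\ell$-lines that are not heavy. The heavy lines are indexed by a set $A'\subseteq Y_1\times\dots\times Y_{\ell-1}$ of density at most $\rho^{\ell-1}$. Partition $A'$ by induction, and put $A_j=A\cap(A'_j\times Y_\ell)$ for $j<\ell$. ∎

**Lemma 13.** If $k\ge3$ and $F_1,\dots,F_k$ are all $\sigma$-small, then $|\Lambda(F_1,\dots,F_k)|\le3k\,\sigma^{2+1/k}$.

*Proof.* We first replace $F_k$ by a function of small $L^2$ norm, using duality as in the dense model theorem [Gow10, RTTV08]. The minimax theorem gives
$$\min_{\|G\|_2\le\sigma}\ \max_{\varphi\in\mathcal K_k}\mathbb E(F_k-G)\varphi=\max_{\varphi\in\mathcal K_k}\big(\mathbb E\,F_k\varphi-\sigma\|\varphi\|_2\big)\le\sigma^3.$$
Let $G$ attain the minimum. By (8), replacing $F_k$ by $G$ changes $\Lambda$ by at most $\sigma^3$.

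Put $\tau=\sigma^{1/k}$, so that $\sigma\le\tau^2\le1$. Split $G$ into three parts according to its absolute value.

*Values $|G|\le\tau$.* By Lemma 11, this part contributes at most $3\tau\sigma^2$.

*Values $|G|>1/\tau$.* This part has $L^1$ norm at most $\tau\|G\|_2^2$, so it contributes at most $\tau\sigma^2$.

*Values $\tau<|G|\le1/\tau$.* These occur on a set $A\subseteq X_{-k}$ of density at most $\sigma^2/\tau^2=(\tau^2)^{k-1}$. Partition $A$ into $A_1,\dots,A_{k-1}$ by Lemma 12 with $\rho=\tau^2$. Put
$$G_j=G1_{A_j},\qquad\varphi_j=\mathbb E_{x_j}\Big[G_j\prod_{i\ne j,k}F_i\Big].$$
By (8), $\tau\varphi_j\in\mathcal K_j$. Cauchy–Schwarz on each $j$-line gives $\|\varphi_j\|_2\le\tau\|G_j\|_2$. Since $F_j$ is $\sigma$-small, the contribution of $G_j$ is
$$|\mathbb E\,F_j\varphi_j|\le\sigma\tau\|G_j\|_2+\sigma^3/\tau\le\sigma\tau\|G_j\|_2+\tau\sigma^2.$$
The $G_j$ have disjoint supports, so $\sum_j\|G_j\|_2\le\sqrt{k-1}\,\sigma$.

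Adding all the contributions gives $|\Lambda|\le(k+4+\sqrt{k-1})\,\tau\sigma^2\le3k\tau\sigma^2$. ∎

*Proof of Proposition 9.* For $j<k$ the claimed bound exceeds 1. For $k\le j\le M$, take $\sigma=\sqrt{k/j}$. Write $1_T=\prod_if_i$, so that
$$\mathbb E[1_T\,\chi(c)]=\Lambda\big(f_1\chi(c_1),\dots,f_k\chi(c_k)\big).$$
By Lemma 10, all $k$ arguments are $\sigma$-small except for fewer than $k\sigma^{-2}=j$ characters. Lemma 13 gives $a_j\le3k(k/j)^{1+1/(2k)}$. Finally, $k^{1/(2k)}\le4/3$. ∎

### 5.2 Proof of Theorem 3

**The protocol.** Choose two independent random characters $\chi$. For each of them, player $i$ announces $\chi(c_i)$. Accept if the product of the announced signs is 1 both times. This costs $2k$ bits and has one-sided error $1/4$.

**The density of $S$.** By (8), $|\mathbb E\,\chi(c)|\le\|\chi\circ c_1\|_\square\le M^{-3}$ for nontrivial $\chi$. So
$$M\mu(S)=\sum_\chi\mathbb E\,\chi(c)\ge1-(M-1)M^{-3}\ge\tfrac78.$$

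**The nondeterministic bound.** Put $\alpha=1/(2k)$. If $T\subseteq S$ is a cylinder intersection, then $\mathbb E[1_T\chi(c)]=\mu(T)$ for every $\chi$. Hence $\mu(T)=a_M\le4k^2M^{-1-\alpha}$. Covering $S$ therefore requires at least $M^\alpha/(5k^2)$ cylinder intersections.

**The density inequality.** Let $T$ be any cylinder intersection, with $p=\mu(T)>0$. Each $a_j$ is at most $p$. With $J=p^{-1/(1+\alpha)}$, Proposition 9 gives
$$M\mu(T\cap S)\le\sum_ja_j\le\int_0^\infty\min(p,4k^2y^{-1-\alpha})\,dy\le pJ+8k^3J^{-\alpha}=(1+8k^3)\,p^{1/(2k+1)}.$$
Divide by $M\mu(S)\ge7/8$. ∎

**Examples.** Let $q$ be a power of 2. A nontrivial character of the inner product on $\mathbb F_q^6$ gives a $q^6\times q^6$ Hadamard matrix, whose $\square$-norm is at most $q^{-3}$. So Theorem 3 applies with $k=3$ and $M=q$, which gives the example in the introduction.

For general $k$ and $n\geq 2^k$, let $x_j\in\mathbb F_{2^n}$, and let $c_i$ be the first $m=\lfloor n/2^k\rfloor$ bits of $\prod_{j\ne i}x_j$. Lemma 4 verifies the hypothesis. This gives a second constant-versus-linear separation for every fixed $k$, with no use of algebraic geometry.

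## 6. What remains open

Our methods give no new bound for Exactly-$N$, for the corners problem, or for the particular function of [KLM24]. They do not pass the barrier of $\log n$ players.

The function in Theorem 2 is concretely defined, but we do not claim that it is computable in polynomial time, because validity quantifies over all $y\in\mathbb F_2^m$. We also do not know whether a total function can have $\mathrm R_0=O(1)$ and $\mathrm D=n^{\Omega(1)}$.
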